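\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\E}{\mathbf E}
\newcommand{\ls}{\mathsf s}
\newcommand{\lo}{\mathsf e}

\begin{document}

\title[Mixing random graphs on surfaces]{Mixing random graphs on surfaces\\
{\footnotesize or \emph{Comment couper deux graphes en quatre}}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix an orientable surface, and consider the labelled graphs with $n$ vertices and $m$ edges that embed in it. We show that the Markov chain which moves one edge at a time mixes in polynomial time, with an exponent independent of $m$, for all $m$ up to within a constant of the maximum. The chain which adds and deletes edges also mixes in polynomial time, at every fugacity. The proof uses no asymptotic enumeration. It shows that a planar graph can be divided gradually, in any proportion, with almost no loss of information, and that handles can be shrunk by zipping geodesics together.
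\end{abstract}
\maketitle

\section{Introduction}

A random combinatorial object can be obtained in two ways. One may count the objects so precisely that a uniform one can be assembled from the numbers. Or one may start anywhere, make small random changes, and wait. The second method takes no theory to implement, but is worth little until one knows how long to wait. We show that for graphs on a fixed surface a polynomial wait suffices, uniformly in the number of edges.

Let $\cG_g(n)$ be the set of simple graphs on $\{1,\dots,n\}$ that embed in the orientable surface of genus $g$; no embedding is recorded. Let $\cG_g(n,m)$ consist of those with $m$ edges.

The \emph{relocation chain} on $\cG_g(n,m)$ picks a uniform edge and a uniform pair of vertices. With probability $1/2$ it replaces the edge by the pair, provided the result lies in $\cG_g(n,m)$. It is reversible for the uniform law. The \emph{Glauber dynamics} on $\cG_g(n)$ with fugacity $\lambda>0$ picks a uniform pair and deletes it if it is an edge. With probability $\lambda/(1+\lambda)$ it then adds that pair, provided the result lies in $\cG_g(n)$. It is reversible for the law proportional to $\lambda^{e(G)}$. Mixing times are in total variation, from the worst starting state.

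\begin{thm}\label{thm:main}
For every $g\ge0$ there is a constant $C$ such that the following hold.
\begin{enumerate}
\item[(a)] For all $n$ and all $1\le m\le 3n-C$, the relocation chain on $\cG_g(n,m)$ has relaxation time and mixing time at most $n^C$.
\item[(b)] For all $n\ge2$ and $\lambda>0$, the Glauber dynamics on $\cG_g(n)$ has relaxation time and mixing time at most $(n(\lambda+\lambda^{-1}))^C$.
\end{enumerate}
\end{thm}

A graph in $\cG_g(n)$ has at most $3n-6+6g$ edges, so (a) omits only boundedly many values of $m$. The exponent does not depend on $m$, although the typical graph changes radically at $m\approx n/2$ and again at $m\approx n$ \cite{GN,KL,KMS}.

For $g=0$ and $\lambda=1$ the Glauber dynamics is a lazy version of the chain of Denise, Vasconcellos and Welsh \cite{DVW}, whose mixing time is recorded as unknown in \cite{FPS}. Planar graphs can be sampled exactly by enumerative methods \cite{BGK,Fusy}. In positive genus the asymptotic count is known \cite{BG,CFGMN}, but we know of no earlier polynomial-time sampler. Our main concerns are positive genus and a prescribed number of edges.

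The closest earlier work is on maps. Addario-Berry \cite{AB} observed that growing a binary tree changes its closure, in the sense of \cite{FPS}, only locally. Together with \cite{LW}, this gave a growth procedure for maps that are $3$-connected with positive probability. Caraceni and Stauffer used growth procedures to prove polynomial mixing of edge flips on quadrangulations \cite{CS1}, and built further such procedures in \cite{CS2}. Gross and \v{S}arkovi\'c \cite{GS} prove polynomial mixing for side matchings of a polygon in fixed genus. These growth procedures control one size parameter. We must control two, and must also pass from maps to graphs.

Here is the plan. To travel from $G$ to $G'$, we divide each into two parts, and pass through graphs made of a shrinking part of $G$ and a growing part of $G'$. As in the method of Jerrum and Sinclair \cite{JS}, the two unused parts form another graph of the same size, and this bounds the congestion. Section~\ref{sec:divide} defines such divisions, and shows that they pass from a class to lists and trees built from it. The main tool there is a linear program with random costs. Section~\ref{sec:three} divides $3$-connected planar graphs, by showing that a binary tree can be cut anywhere through local changes of its closure. Section~\ref{sec:planar} deduces the planar case, Section~\ref{sec:handles} removes handles, and Section~\ref{sec:mixing} proves Theorem~\ref{thm:main}. Section~\ref{sec:conc} collects some questions.

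\section{Definitions}\label{sec:def}

Graphs are finite and simple, and are taken up to isomorphism unless called labelled. They may have one root, or two ordered roots called \emph{poles}. Write $s(G)=(v(G),e(G))$ for the numbers of vertices and edges, and $|G|=v(G)+e(G)$. The \emph{weight} $w(G)$ is the reciprocal of the number of automorphisms fixing the roots. Thus an unrooted graph has $v(G)!\,w(G)$ labellings. For a list of graphs, $w$ is multiplied and $s$ is added over the members. A \emph{packet} is a list of length $O(1)$, possibly empty.

Implied constants depend only on $g$. We write $a\lesssim b$ if $a\le N^{O(1)}b$, where $N\ge2$ bounds the sizes of the objects involved. Recall that genus is additive over components \cite{MT}.

Say that $H$ \emph{encodes} $G$ if $G$ can be rebuilt from $H$ by a fixed rule of the following kind. The rule is invariant under relabelling; it takes as advice $O(1)$ vertices of $H$ and $O(1)$ polynomially bounded integers; and it removes and adds only $O(1)$ vertices. Every labelled copy of $G$ is then rebuilt from a labelled copy of $H$. Counting labelled copies gives, for each rule,
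\begin{equation}\label{eq:encode}
\sum_{G\text{ encoded by }H}w(G)\lesssim w(H).
\end{equation}

A \emph{splitting} replaces a vertex by two non-adjacent vertices $u',u''$ which share out its edges, in such a way that the result, with the edge $u'u''$ added, has genus at most $g$. In Sections~\ref{sec:divide}--\ref{sec:planar} we take $g=0$. Two graphs are \emph{close} if they become isomorphic after $O(1)$ splittings of each, followed by the removal of components having $O(1)$ vertices in total. Here roots are ignored, and a list stands for the disjoint union of its members. The isomorphism \emph{pairs} all but $O(1)$ of the vertices and edges of the two graphs. Deleting $O(1)$ edges preserves closeness, since an edge can always be split off as a component.

We use two criteria for closeness. A \emph{corner} of an embedded graph is a pair of consecutive half-edges at a vertex.

\smallskip
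\noindent\textbf{(C1)} \emph{Two embedded graphs with the same edges and corners, apart from $O(1)$ exceptions, are close.} Indeed, split both at all exceptional corners. The exceptional edges become components, and what remains is the same on both sides.
\smallskip

To \emph{decorate} a vertex is to identify it with the root of a planar graph. To decorate an edge is to replace it by a graph with two poles which remains planar when its poles are joined. Neither operation increases genus. A decoration can be detached by at most two splittings, and a splitting of an undecorated vertex remains valid when the edges are decorated. Detaching first and splitting afterwards, we obtain the second criterion.

\smallskip
\noindent\textbf{(C2)} \emph{Decorate two close graphs so that paired vertices and edges carry the same decorations, apart from $O(1)$ exceptions. If the exceptional decorations, including all unpaired ones, form close packets, then the decorated graphs are close.}

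\begin{lem}\label{lem:simulate}
If $H$ and $H'$ are close then, up to isolated vertices, $H$ can be turned into $H'$ by $O(|H|+1)$ additions and deletions of edges. Every intermediate graph has genus at most $g$, has size $s(H)+O(1)$, and encodes $H$ or $H'$.
\end{lem}
\begin{proof}
Embed the result of a splitting together with $u'u''$. Slide the edges at $u''$ along $u'u''$ to $u'$, one at a time in rotation order. The graph stays embedded, each slide is a deletion followed by an addition, and at the end $u''$ is isolated. Run backwards, this performs the splitting.

Now perform the splittings of $H$, and delete the edges of the components to be removed. Then add those removed from $H'$, and undo the splittings of $H'$. A graph in the first half gives back $H$ on identifying $O(1)$ named pairs of vertices and correcting $O(1)$ edges and isolated vertices. The second half is symmetric.
\end{proof}

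\section{Dividing lists and trees}\label{sec:divide}

A class $\cA$ of connected planar graphs is \emph{divisible} if each $A\in\cA$ can be given a random sequence $(\alpha_t,X_t,Y_t)_{0\le t\le T}$, called its \emph{division}, with the following properties. We have $T\lesssim1$ and $1=\alpha_0\ge\dots\ge\alpha_T=0$, the $X_t$ and $Y_t$ are packets from $\cA$, and
\begin{enumerate}
\item[(D1)] $X_0=A$, $X_T$ is empty, and $X_t$ is close to $X_{t+1}$;
\item[(D2)] $s(X_t)=\alpha_ts(A)+O(1)$ and $s(Y_t)=(1-\alpha_t)s(A)+O(1)$;
\item[(D3)] for all packets $X,Y$,
\[
\sum_{A\in\cA}w(A)\,\E\#\{t:(X_t,Y_t)=(X,Y)\}\lesssim w(X)w(Y).
\]
\end{enumerate}
Think of $X_t$ as the part that is kept and $Y_t$ as a record of the rest. No continuity is asked of $Y_t$.

By (D1) and (D2), $(\alpha_t-\alpha_{t+1})|A|=O(1)$. We may therefore \emph{drive} a division by a real parameter $\alpha$. Use the index $0$ at $\alpha=1$, the index $T$ at $\alpha=0$, and $\min\{t:\alpha_t\le\alpha\}$ in between, making each jump one unit at a time. Then (D2) holds throughout with $\alpha$ in place of $\alpha_t$.

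A graph has $\lesssim1$ rootings, and their weights agree up to polynomial factors. So if two classes have the same underlying unrooted graphs and one is divisible, so is the other.

\subsection{Balanced paths}

Given a list of vectors, we wish to remove them gradually, so that the remaining sum stays proportional to the total and the remaining set is nearly uniform. Morris and Sinclair \cite{MS} achieved this approximately, with their balanced almost uniform permutations. The next lemma gives exact balance, at the price of a few fractional coordinates. Logistic costs were used for a different counting purpose in \cite{BS}.

\begin{lem}\label{lem:balance}
Let $x_1,\dots,x_k$ be vectors with first coordinate $1$ whose span has dimension $d$. There is a random continuous map $\varphi:[0,1]\to[0,1]^k$ with
\begin{equation}\label{eq:balance}
\sum_i\varphi_i(\alpha)x_i=\alpha\sum_ix_i
\end{equation}
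and the following properties. The interval $[0,1]$ is cut into at most $k^d$ intervals, each marked by a pair $(F,U)$ of disjoint index sets with $|F|=d$. On such an interval $\varphi$ is affine, equals $1$ on $U$, and equals $0$ outside $F\cup U$. Any given pair $(F,U)$ occurs with probability at most $(4k)^d\big/\binom{k-d}{|U|}$.
\end{lem}
\begin{proof}
Let $\theta_1,\dots,\theta_k$ be independent, with $\mathbf P(\theta_i<u)=e^u/(1+e^u)$. Let $\varphi(\alpha)$ minimize $\sum\theta_i\varphi_i$ over $\varphi\in[0,1]^k$ satisfying \eqref{eq:balance}.

If $F$ indexes a basis of the span, let $\psi_F$ be the linear functional with $\psi_F(x_i)=\theta_i$ for $i\in F$. Put $U_F=\{i\notin F:\theta_i<\psi_F(x_i)\}$. Almost surely there are no ties outside $F$. The dual program attains its optimum at some $\psi_F$, and complementary slackness forces every minimizer to be $1$ on $U_F$ and $0$ outside $F\cup U_F$. The coordinates in $F$ are then determined by \eqref{eq:balance}, and are affine in $\alpha$. So the minimizer is unique. The formula given by $F$ is valid exactly when its coordinates lie in $[0,1]$, which is a closed interval of values of $\alpha$. These intervals cover $[0,1]$, and this proves everything but the probability bound.

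Fix $(F,U)$. We may assume $0<|U|<k-d$, as otherwise the bound is trivial. We may also assume that \eqref{eq:balance} has a solution $\varphi\in[0,1]^k$ of this form for some $\alpha$; fix one, deterministically. First coordinates give $|U|\le\alpha k\le|U|+d$, so $1/k\le\alpha\le1-1/k$. Condition on $(\theta_i)_{i\in F}$ and write $u_i=\psi_F(x_i)$. Since $\sum\varphi_iu_i=\alpha\sum u_i$, the conditional probability that $U_F=U$ is
\[
\prod_{i\notin F}\frac{e^{\varphi_iu_i}}{1+e^{u_i}}
=\prod_{i\notin F}\frac{e^{\alpha u_i}}{1+e^{u_i}}\;\prod_{i\in F}e^{(\alpha-\varphi_i)\theta_i}.
\]
Each factor in the first product on the right is at most $\eta=\alpha^\alpha(1-\alpha)^{1-\alpha}$, and $\eta\ge1/2$. The density of $\theta_i$ is at most $e^{-|u|}$ and $|\alpha-\varphi_i|\le1-1/k$, so each factor in the second has mean at most $2k$. The probability is thus at most $(4k)^d\eta^k$. Finally,
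\[
\eta^k\le\alpha^{|U|}(1-\alpha)^{k-d-|U|}\le\binom{k-d}{|U|}^{-1}.\qedhere
\]
\end{proof}

Let $\sigma$ be a function on $\cA$ that is within $O(1)$ of a linear function of $s$. For a list $L=(A_1,\dots,A_k)$ put $\hat s(L)=(k,s(L),\sum\sigma(A_i))$.

\begin{lem}\label{lem:lists}
If $\cA$ is divisible, then lists $L$ from $\cA$ have divisions $(\alpha_t,X_t,Y_t)$ in which $X_t,Y_t$ are lists of any length, and \textup{(D2)} holds for $\hat s$. In \textup{(D3)} the sum is over all lists. The list $X_0$ is a reordering of $L$, $X_T$ is empty, and $X_t,X_{t+1}$ have the same members apart from two close packets.
\end{lem}
\begin{proof}
Apply Lemma~\ref{lem:balance} to $x_i=\hat s(A_i)$, so $d\le4$. Independently choose divisions $(X^i,Y^i)$ of the $A_i$. As $\alpha$ decreases from $1$ to $0$, drive the $i$th division by $\varphi_i(\alpha)$, changing one index at a time. It may run backwards as well as forwards, but the total number of steps is $\lesssim1$.

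On an interval marked $(F,U)$, let $X$ list the $A_i$ with $i\in U$, in order, followed by the packets $X^i$ with $i\in F$. Let $Y$ list the $A_i$ with $i\notin F\cup U$, followed by the packets $Y^i$ with $i\in F$. An index enters or leaves $F$ only when $X^i$ is $A_i$ or is empty, which gives the claim about consecutive lists. Property (D2) follows from \eqref{eq:balance}, as only $d$ members contribute an error.

For (D3), fix $X$ and $Y$. There are $\lesssim1$ choices for $k$, $F$ and the lengths of the packets. These determine $|U|$ and the packets themselves. Each of the $\binom{k-d}{|U|}$ choices of $U$ then determines $A_i$ for all $i\notin F$. Whatever the remaining members are, the probability that $(F,U)$ occurs cancels this binomial coefficient up to a polynomial factor, and the event is independent of the divisions. Now sum over $A_i$ for $i\in F$, using (D3) for $\cA$.
\end{proof}

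\subsection{Bouquets and trees}

Suppose the members of $\cA$ all have one root, or all have two non-adjacent poles which can be joined in the plane. Suppose also that each has a non-root vertex. A \emph{bouquet} is obtained by identifying the roots of finitely many members. In the case of poles it may also have the edge joining them, the \emph{pole edge}.

\begin{prop}\label{prop:bouquet}
Let $\cA$ be divisible. In the one-root case, the class of all bouquets is divisible. In the two-pole case, so is any class of bouquets which contains all those with the pole edge.
\end{prop}
\begin{proof}
The weight of a bouquet is the sum of $w(L)/k!$ over the lists $L$ that form it, where $k$ is the length of $L$. Choose $L$ in proportion to these terms and divide it by Lemma~\ref{lem:lists}. Form the bouquets of $X_t$ and of $Y_t$. In the two-pole case, add the pole edge at the first step and keep it in all later bouquets. At the last step discard the trivial bouquet that remains.

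Consecutive bouquets are close by (C2). The size of a bouquet is a linear function of $\hat s$ up to $O(1)$, which gives (D2). If $X_t$ and $Y_t$ have lengths $k_1$ and $k_2$, then $k_1+k_2=k+O(1)$, so $1/k!\lesssim1/(k_1!\,k_2!)$. This gives (D3).
\end{proof}

Now consider $k$ nodes and $k-1$ \emph{slots}, each slot owned by a node. An \emph{assembly} places one node at the root and one in each slot, so as to form a tree.

\begin{lem}\label{lem:assembly}
There are $(k-1)!$ assemblies. Suppose two such systems have the same nodes and slots apart from $O(1)$ exceptions, and each common node owns the same slots in both. Then uniform assemblies of the two systems can be coupled so that all but $O(1)$ nodes have the same position.
\end{lem}
\begin{proof}
Two operations preserve uniformity. The first is R\'emy's insertion \cite{Remy}. A new node owning one new slot takes the position of a uniformly chosen node, which moves into the new slot. Its reverse deletes a node owning one slot.

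The second transfers any set $S$ of slots from a node $a$ to a node $b$. If $b$ lies in no subtree hanging from $S$, keep all positions. Otherwise exchange the positions of $a$ and $b$. The result is an assembly, in which $a$ hangs below $S$ exactly in the second case. So the opposite transfer is the inverse map.

Transfers lead to the system in which one node owns no slot and every other node owns one, and this has $(k-1)!$ assemblies. For the coupling, first insert the new nodes. Then use $O(1)$ transfers to give them their common slots and the right numbers of exceptional slots. By counting, exactly one exceptional slot can be left with each old exceptional node. Delete these nodes. Each operation affects at most two positions.
\end{proof}

Let $\cP$ be a class of \emph{pieces}, of one of two kinds. Either each piece has one root, and its slots are its other vertices. Or each has two poles, its slots are its edges other than the pole edge, and $\cP$ is closed under exchanging the poles. Say that $\cP$ \emph{generates} $\cT$ if the labelled members of $\cT$ are exactly the graphs obtained, each in one way, by decorating every slot of a piece with a member of $\cT$. We assume that the pieces making up $G\in\cT$ have total size $O(|G|)$, and that $\cP$ has a piece with no slots and a piece with two.

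\begin{prop}\label{prop:tree}
If $\cP$ is divisible and generates $\cT$, then $\cT$ is divisible.
\end{prop}
\begin{proof}
Call a list of $k$ pieces \emph{balanced} if it has $k-1$ slots. Iterating the decomposition writes $w(G)$ as a sum, over trees of pieces, of products of weights. Numbering the pieces in all $k!$ ways turns such a tree into a balanced list with an assembly. Hence
\begin{equation}\label{eq:tree}
w(G)=\sum_{L\text{ balanced}}\frac{w(L)}{k}\,\mathbf P(\text{a uniform assembly of $L$ gives }G).
\end{equation}
In the two-pole case each piece is inserted into its slot in an independent uniform direction. This does not affect \eqref{eq:tree}, since exchanging poles preserves weights.

Given $G$, choose $L$ and its assembly according to \eqref{eq:tree}. When $G$ is summed against $w$, the assembly is uniform given $L$. Divide $L$ by Lemma~\ref{lem:lists}, with $\sigma$ the number of slots. By (D2), each $X_t$ and $Y_t$ becomes balanced on appending $O(1)$ fixed pieces with zero or two slots.

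Consecutive completed lists $X_t$ differ in two close packets, whose pairing identifies all but $O(1)$ of their slots. Lemma~\ref{lem:assembly} therefore lets us maintain a uniform assembly of them. We resample the direction of each piece that is new or has moved. Assemble the completed $Y_t$ uniformly and independently. At the last step discard the single piece that remains of $X$.

The size of an assembled graph is a linear function of $\hat s$ up to $O(1)$, which gives (D2). Property (D3) follows from Lemma~\ref{lem:lists} and \eqref{eq:tree}. For (D1), consider two consecutive graphs. In both, detach the subtree at every piece which is not common, has moved, or occupies an unpaired slot. There are $O(1)$ such pieces. The resulting parts headed by common pieces are the same on both sides. The other parts are two close packets, with identical decorations on paired slots and with unpaired slots emptied. Now apply (C2).
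\end{proof}

\section{Three-connected graphs}\label{sec:three}

The \emph{angular quadrangulation} of a cellularly embedded graph has a black vertex for each vertex, a white vertex for each face, and an edge for each corner. Its faces correspond to the edges of the graph. Call a bipartite map \emph{irreducible} if it is simple and every $4$-cycle bounds a face. On the sphere, a graph with at least six edges is $3$-connected exactly when its quadrangulation is irreducible \cite[Theorem 3.1]{FPS}. By Whitney's theorem its embedding is then unique up to reflection, so its weight lies between $1$ and an inverse polynomial.

To \emph{cap} a face bounded by a $6$-cycle, fill it with a ring of six quadrangles, followed by three quadrangles around a new white vertex. A path through the cap between two vertices of the hexagon has length at least three, with equality only if they are adjacent. It follows that capping preserves irreducibility.

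\subsection{The closure bijection}

In this section a \emph{tree} is a nonempty plane tree whose nodes have degree three, counting dangling half-edges called \emph{stems}. Its nodes are properly coloured black and white. Fusy, Poulalhon and Schaeffer \cite[Theorem 1.1]{FPS} prove that \emph{closure} is a bijection from such trees to irreducible dissections of a hexagon into quadrangles with at least one inner vertex. The nodes become the inner vertices. We restate their construction \cite[Section 4.1]{FPS} in terms of faces.

Walk around the tree, writing $\ls$ for each stem and $\lo$ for each side of an edge between nodes. Give $\ls$ height $2$ and $\lo$ height $-1$; the resulting cyclic word has height $6$. Expand $\lo$ to ``$)$'' and $\ls$ to ``$)((($'', and match parentheses cyclically. The closure has one quadrangle for each stem, whose sides are the four parentheses of that stem. Its first side is glued to the side with which it is matched. The sides matched to the two sides of a tree edge are glued to each other. The six unmatched sides form the hexagon.

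Cap the closure of $T$, and let $\Gamma(T)$ be the corresponding $3$-connected graph. If $T$ has $i$ black and $j$ white nodes then $s(\Gamma(T))=(i+6,i+j+11)$. Naming an embedding and the cap recovers $T$, so $\Gamma$ has $\lesssim1$ preimages of any graph. We apply $\Gamma$ to a packet of trees member by member.

Quadrangles are edges of $\Gamma(T)$, and gluings are corners. By (C1), two packets of trees have close images if they share their stems, edges and matched pairs, apart from $O(1)$ exceptions. We also note that a \emph{rewriting}, which replaces a factor of bounded length by another of bounded length and the same height, changes only $O(1)$ matched pairs. Indeed, the pairs straddling the factor do so at distinct heights, and only those within $O(1)$ of the height of the factor are affected.

Growing a stem into a node is the rewriting $\ls\to\lo\ls\ls\lo$, so this recovers the locality observed in \cite{AB}.

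\subsection{Cutting a tree}

Cutting a tree in two can change many matched pairs at once. We spread the change over many steps, in the spirit of the slit-slide-sew bijections of \cite{Bet}.

\begin{lem}\label{lem:cut}
Let $T_1,T_2$ be obtained by cutting an edge of $T$ into two stems. There is a sequence of $O(|T|)$ trees, starting with $T$, each formed by adding at most four nodes to $T_1$ and $T_2$ and joining them. Consecutive trees have close images under $\Gamma$, and the image of the last is close to $(\Gamma(T_1),\Gamma(T_2))$.
\end{lem}
\begin{proof}
Take corners $c_1$ of $T_1$ and $c_2$ of $T_2$, at nodes of opposite colours. Let $A$ and $B$ be the words of $T_1$ and $T_2$ read from these corners. We create a stem just after $c_i$. If the next letter is $\ls$, grow that stem into a node, which gives $\lo\ls\ls\lo$. If it is $\lo$, insert two nodes into that edge, with one stem on each side, so that both sides become $\lo\ls\lo\lo$. In either case the first new stem belongs to a node of the colour opposite to that at $c_i$. Join these two stems to get a tree $J(c_1,c_2)$. Its word differs by $O(1)$ rewritings from the cyclic word
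\[
A\,\lo\lo\lo\,B\,\lo\lo\lo .
\]
Start with the corners just before the two cut stems. Then $A=\ls A'$ and $B=\ls B'$, and the word $A'\lo B'\lo$ of $T$ also differs from the displayed word by two rewritings.

Suppose $A$ and $B$ both have a prefix of negative height. Write $A=uA_0$ and $B=u'B_0$, where $u,u'$ are the shortest prefixes of height $-1$. Move $c_1$ past $u$ and $c_2$ past $u'$. Both colours change, since $u$ and $u'$ contain odd numbers of letters $\lo$. The old and new cyclic words are
\[
A_0\,(\lo\lo\lo\,u')\,B_0\,(\lo\lo\lo\,u)
\qquad\text{and}\qquad
A_0\,(u\,\lo\lo\lo)\,B_0\,(u'\,\lo\lo\lo).
\]
All parentheses of $u$ except the first are matched within $u$, and likewise for $u'$. For the purposes of matching, each therefore acts as a single $\lo$. So only $O(1)$ pairs change, and the two joins have close images.

Each step raises the least prefix height of $A$ and of $B$ by one. After $O(|T|)$ steps one of them, say $B$, has no prefix of negative height. Then all closing parentheses of $B$ except the first are matched within $B$, which acts as $\ls\ls\ls$. The factor $\lo\lo\lo B\lo\lo\lo$ thus acts as a bounded word of height zero. Apart from $O(1)$ pairs, the matching is now that of the separate cyclic words $A$ and $B$.
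\end{proof}

\begin{prop}\label{prop:three}
The class of $3$-connected planar graphs is divisible.
\end{prop}
\begin{proof}
Call two trees \emph{related} if they become identical after cutting $O(1)$ edges and discarding components with $O(1)$ nodes in total. A \emph{planted} tree is one rooted at a stem of a black node.

Planted trees are assemblies of five kinds of piece. One is a stem, with no slots. The other four are a black node with any subset of its two white children, each child providing two slots. A finite class of pieces is trivially divisible. The proof of Proposition~\ref{prop:tree}, with all weights equal to $1$, thus divides each planted tree into planted trees $X_t,Y_t$, possibly empty. These satisfy (D2) for the numbers of black and white nodes, and (D3), and consecutive $X_t$ are related.

Now let $K$ be $3$-connected and planar. Delete one edge of its quadrangulation. This leaves an irreducible dissection of a hexagon, which is the closure of a tree $T$. By (C1), $K$ is close to $\Gamma(T)$, and $T$ determines $K$ up to $O(1)$ choices. Grow a stem of $T$ if necessary to obtain a related planted tree, and divide that tree.

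To pass between two related trees, make the cuts in the first by Lemma~\ref{lem:cut}, exchange the discarded components, and undo the cuts in the second. Every intermediate packet determines one of the two trees up to $\lesssim1$ choices; pair it with the $\alpha_t$ and $Y_t$ belonging to that tree. Finally apply $\Gamma$ throughout. Properties (D1) and (D2) are immediate. For (D3), all the correspondences used have $\lesssim1$ preimages, and all weights are within polynomial factors of $1$.
\end{proof}

\section{Planar graphs}\label{sec:planar}

A \emph{network} is a graph with two poles which, with the pole edge included, is a single edge or is $2$-connected and planar. A \emph{core network} is a $3$-connected planar graph with one edge deleted, the ends of that edge being the poles. A \emph{branch} is either a path of at least two edges between the poles, or a subdivision of a core network.

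\begin{lem}\label{lem:branch}
The class of branches is divisible.
\end{lem}
\begin{proof}
Paths are trivially divisible. Core networks are divisible by Proposition~\ref{prop:three}: restore the missing edge, divide, and delete an edge from each member of each packet.

Any other branch is a core network $K$ with $e$ edges, together with a composition of some $b\ge0$ into $e$ nonnegative parts, which count the subdividing vertices. Its weight is the sum of $w(K)$ over the compositions that produce it. Choose one of these uniformly, and drive the division $(X,Y)$ of $K$ by $\alpha$. Append a path of two edges to $X$, and regard it as one further part. Distribute $b_1=\lfloor\alpha b\rfloor$ subdividing vertices among the $e(X)+1$ parts by a uniform composition, changing $b_1$ one unit at a time. Independently, do the same for $Y$ with $b_2=b-b_1$ vertices. The additional path in $X$ is created at the first step and discarded at the last.

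Uniformity of the first composition can be maintained locally. To add a unit, choose a part with probability proportional to its value plus one. To remove a specified part, merge it into a uniformly chosen other part. Both operations preserve uniformity, since each outcome receives the same total probability. Their time reversals remove a unit and add a part. So each step alters $O(1)$ parts.

Two packets of paths whose total lengths differ by $O(1)$ are close, and hence (C2) gives (D1). Property (D2) is clear. Property (D3) follows from that for $K$ and the inequality
\[
\binom{b+e-1}{b}\lesssim\binom{b_1+e(X)}{b_1}\binom{b_2+e(Y)}{b_2}.
\]
This holds by Stirling's formula, because $(b_1,e(X))=\alpha(b,e)+O(1)$ and $(b_2,e(Y))=(1-\alpha)(b,e)+O(1)$.
\end{proof}

\begin{prop}\label{prop:connected}
The class of connected planar graphs is divisible.
\end{prop}
\begin{proof}
We use Trakhtenbrot's decomposition \cite{Walsh}. Every network is, in exactly one way, one of the following: a single edge; a series composition of at least two non-series networks; a parallel composition of at least two non-parallel networks; or a core network with its edges replaced by networks.

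It follows that the non-series networks are generated by the following pieces: all bouquets of branches, with or without the pole edge, except the edgeless bouquet and a lone path. These pieces are divisible by Lemma~\ref{lem:branch} and Proposition~\ref{prop:bouquet}. The edge and the triangle have zero and two slots. So Proposition~\ref{prop:tree} shows that non-series networks are divisible.

Their underlying graphs are exactly the planar blocks, namely the single edge and the $2$-connected planar graphs. Thus rooted blocks are divisible, and so are bouquets of them. By the block decomposition, these bouquets generate the rooted connected planar graphs; the single vertex and the triangle have zero and two slots. Apply Proposition~\ref{prop:tree} again and forget the root.
\end{proof}

We can now pass from one planar graph to another.

\begin{prop}\label{prop:exchange}
For planar graphs $G,G'$ there is a random sequence $(H_t,H^*_t)_{0\le t\le T}$ of pairs of planar graphs, with $T\lesssim1$, $H_0=G$ and $H_T=G'$, such that $H_t$ is close to $H_{t+1}$. For each $t$ there is $\alpha\in[0,1]$ with
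\begin{equation}\label{eq:sizes}
\begin{aligned}
s(H_t)&=\alpha s(G)+(1-\alpha)s(G')+O(1),\\
s(H^*_t)&=(1-\alpha)s(G)+\alpha s(G')+O(1).
\end{aligned}
\end{equation}
Moreover, for all $H,H^*$,
\begin{equation}\label{eq:exchange}
\sum_{G,G'}w(G)w(G')\,\E\#\{t:(H_t,H^*_t)=(H,H^*)\}\lesssim w(H)w(H^*).
\end{equation}
\end{prop}
\begin{proof}
A graph with $k$ components has weight $\sum w(L)/k!$, summed over the lists $L$ of its components. Choose such lists $L,L'$ for $G,G'$, of lengths $k,k'$. Divide them independently by Lemma~\ref{lem:lists} and Proposition~\ref{prop:connected}. Drive the division $(X,Y)$ of $L$ by $\alpha$ and the division $(X',Y')$ of $L'$ by $1-\alpha$. Put $H=X\sqcup X'$ and $H^*=Y\sqcup Y'$. Closeness and \eqref{eq:sizes} follow.

The numbers of components of $H$ and $H^*$ are
\[
\kappa=\alpha k+(1-\alpha)k'+O(1),\qquad \kappa^*=(1-\alpha)k+\alpha k'+O(1).
\]
The factorial is log-convex, so $1/(k!\,k'!)\lesssim1/(\kappa!\,\kappa^*!)$. By (D3), the contribution of given lists $X,X',Y,Y'$ to the left side of \eqref{eq:exchange} is therefore
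\[
\lesssim\frac{w(X)w(X')}{\kappa!}\cdot\frac{w(Y)w(Y')}{\kappa^*!}.
\]
A pair $(X,X')$ is a list of the components of $H$ with a marked cut, and similarly for $(Y,Y')$. Summing gives \eqref{eq:exchange}.
\end{proof}

\section{Shrinking handles}\label{sec:handles}

Let $S_h$ be the orientable surface of genus $h\ge1$. The \emph{face-width} of a graph embedded in $S_h$ is the least number of points in which a non-contractible closed curve meets it. For a cellular embedding, this is half the length of a shortest non-contractible cycle of the angular quadrangulation. We use three facts from the work of Robertson and Vitray \cite{RV}; see also \cite[Chapter 5]{MT} and \cite{CFGMN}.
\begin{enumerate}
\item[(F1)] A connected graph embedded in $S_h$ with face-width $R\ge3$ arises from a $3$-connected graph $K$, embedded in $S_h$ with face-width $R$, by replacing edges with planar networks and then attaching connected planar graphs at vertices.
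\item[(F2)] A cellularly embedded graph is simple, $3$-connected and of face-width at least $3$ if and only if its quadrangulation is irreducible.
\item[(F3)] A $3$-connected graph embedded in $S_h$ with face-width at least $2h+3$ is nonplanar, and its embedding in $S_h$ is unique up to homeomorphism.
\end{enumerate}
If $K$ is nonplanar, then the graph in (F1) determines $K$ and its decorations, because $K$ is its only nonplanar $3$-connected component.

We reduce face-width by regluing along leftmost geodesics. Such regluings underlie Chapuy's genus reduction for maps \cite{Chapuy}, and Bouttier and Guitter \cite{BGu} use these geodesics to decompose irreducible planar maps. Here the regluing is done one edge at a time.

Let $Q$ be an irreducible quadrangulation of $S_h$ whose shortest non-contractible cycles have length $2R\ge12$. Any such cycle is isometrically embedded, since a shortcut would yield a shorter one. Choose opposite vertices $o,a$ on one of them, and call the distance from $o$ the \emph{height}. Every edge goes up or down by one.

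For $i=1,2$, let $\gamma_i$ leave $a$ along the first edge of the $i$th half of the cycle, and thereafter always take the leftmost downward edge, until it reaches $o$. At each interior vertex of $\gamma_i$, \emph{all edges on the left go up}. The path $\gamma_i$ is homotopic to the $i$th half, because together their tails form a closed walk of length less than $2R$. So $\gamma_1\cup\gamma_2$ is again a shortest non-contractible cycle. Write $\gamma_i(j)$ for the vertex $j$ steps from $a$.

Fix $3\le k\le R-3$. The \emph{slit} is the path from $\gamma_1(k)$ through $a$ to $\gamma_2(k)$. Cut along it, doubling its edges and interior vertices, to obtain a map $Q'$. On each side of the slit, glue the copy of $\gamma_1$ to the copy of $\gamma_2$ from step $3$ to step $k$. This creates two \emph{seams}, which meet only at the vertex $z=\gamma_1(k)=\gamma_2(k)$. Two hexagonal holes remain, one at each copy of $a$. Cap them, and call the result $Q_k$.

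Before capping, we have gained four vertices, six edges and two faces. The gluing respects orientation, so $Q_k$ is a quadrangulation of $S_h$. Note that the left side of each seam is the left side of $\gamma_1$ or of $\gamma_2$.

\begin{lem}\label{lem:zip}
The quadrangulation $Q_k$ is irreducible, and its shortest non-contractible cycles have length $2(R-k)$. One can recover $Q$ from $Q_k$, given $k$ and $O(1)$ named vertices and edges.
\end{lem}
\begin{proof}
For $3\le j,j'\le k$, the vertices $\gamma_1(j)$ and $\gamma_2(j')$ are at distance at least $6$ in $Q$, by isometry.

We first show that $Q'$ is irreducible. Project a cycle of length $2$ or $4$ in $Q'$ to $Q$. The projection can backtrack only at an end of the slit. But in a simple graph, a closed walk of this length which backtracks does so in two places, and the ends of the slit are too far apart. So the projection is a $4$-cycle and bounds a face. That face has an edge off the slit. Each run of slit edges on its boundary has a doubled endpoint, where the adjoining edge fixes the side of the run. The boundary therefore has only one closed lift, and our cycle bounds a face of $Q'$.

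Next let $Z$ be a cycle of length $2$ or $4$ in $Q_k$ with the caps removed. It suffices to lift $Z$ to $Q'$, which is trivial if $Z$ avoids the seams. Otherwise cut $Z$ at its seam vertices into seam edges and \emph{arcs}. Each arc comes from $Q'$ and has both ends on the same $\gamma_i$; call $i$ its type. If all arcs have the same type, lift the seam edges to that $\gamma_i$, and we are done.

Suppose both types occur. An arc of length one would be parallel to an edge of $\gamma_i$, so $Z$ consists of two arcs of length two. If their ends had equal height, each would project to a walk backtracking at its midpoint, which is not an end of the slit. Hence both arcs go down from their upper end, and this end is not $z$. At that vertex the two types lie on opposite sides of the seam, and the edges on the left go up. This is a contradiction, and $Q_k$ is irreducible.

The seams and caps form a contractible set $D$. Collapsing $D$ gives the same space as collapsing the slit in $Q$. A non-contractible cycle of $Q_k$ either avoids $D$, and so has length at least $2R$, or has an excursion from $D$ which is nontrivial in this quotient. Closing that excursion along the slit, with at most $2k$ edges, gives a non-contractible closed walk in $Q$. So the excursion has length at least $2(R-k)$. The part of $\gamma_1\cup\gamma_2$ outside the slit attains this bound.

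Finally, name $o$, the caps and the first edge of each seam, and remove the caps. The old heights still change by one along edges, and every vertex other than $o$ still has a lower neighbour. They are therefore the distances from $o$. Each seam always takes the leftmost downward edge, so the seams can be found and the gluing undone.
\end{proof}

\begin{prop}\label{prop:flatten}
Every graph $G$ of genus at most $g$ is joined to a planar graph by a sequence of $\lesssim1$ graphs of genus at most $g$, in which consecutive graphs are close. Each of them has size $s(G)+O(1)$ and encodes $G$.
\end{prop}
\begin{proof}
It suffices to find such a sequence that decreases the sum of the squared genera of the components, and to repeat at most $g^2$ times. Choose a component of genus $h\ge1$, embedded in $S_h$ with face-width $R$. Put $R_0=2g+3$.

Suppose $R\le R_0+3$. Split the $R$ vertices on a non-contractible simple closed curve, along that curve. The result is close to $G$ and encodes it. The curve now misses the graph, and we cut the surface along it. What remains of the component embeds in a surface of genus $h-1$, or in two surfaces of positive genera summing to $h$. In both cases the sum of squares decreases.

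Otherwise, take $K$ from (F1) and let $Q$ be its quadrangulation. For $3\le k\le R-R_0$, let $K_k$ be the graph whose quadrangulation is $Q_k$. By Lemma~\ref{lem:zip}, (F2) and (F3), it is $3$-connected, nonplanar and uniquely embedded in $S_h$.

Every face of $Q$ is a face of $Q_k$, so the edge decorations of $K$ carry over. So do the vertex decorations off the slit. The decoration at a doubled vertex of $\gamma_i$ goes to its copy on the left of $\gamma_i$, where we count $a$ as belonging to $\gamma_1$. Those at $\gamma_1(k)$ and $\gamma_2(k)$, if these are black, go to $z$ and to a fixed black vertex of a cap. Together with the other components of $G$, this defines a graph $G_k$ of size $s(G)+O(1)$.

From $Q$ to $Q_3$, and from $Q_k$ to $Q_{k+1}$, only $O(1)$ faces and gluings change, and only $O(1)$ vertex decorations move. By (C1) and (C2), consecutive graphs are close. Once its component is named, $K_k$ is determined by $G_k$, together with its decorations and, up to reflection, its embedding. So Lemma~\ref{lem:zip} shows that $G_k$ encodes $G$. At $k=R-R_0$ the component is embedded with face-width at most $R_0$, and we finish as in the first case.
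\end{proof}

It follows that \emph{Proposition~\ref{prop:exchange} holds for graphs of genus at most $g$}. First make $G$ planar by Proposition~\ref{prop:flatten}, keeping $H^*=G'$. Then apply Proposition~\ref{prop:exchange} to the planar graphs obtained from $G$ and $G'$. Finally reverse the sequence for $G'$, keeping $H^*=G$. The bound \eqref{eq:exchange} is preserved by \eqref{eq:encode}.

By Lemma~\ref{lem:simulate}, we may further assume that \emph{consecutive $H_t$ differ by at most one edge, up to isolated vertices}. To retain \eqref{eq:exchange}, pair each inserted graph with $H_t^*$ or $H_{t+1}^*$, according to whether it encodes $H_t$ or $H_{t+1}$.

\section{Mixing}\label{sec:mixing}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat both chains together, taking $\lambda=1$ in case (a). From now on $\lesssim$ hides powers of $n(\lambda+\lambda^{-1})$. Let $\pi$ be the reversible law, $Z$ its normalizing constant, and $\cE$ the Dirichlet form. We shall prove $\operatorname{Var}_\pi f\lesssim\cE(f)$ for all $f$. Both chains have nonnegative spectrum, and $\log(1/\min\pi)\lesssim1$, so the mixing bounds follow \cite[Chapter 12]{LP}.

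Every possible transition has probability $\gtrsim1$. Suppose a random path of transitions has length $\lesssim1$ and visits each state $X$ on average $\lesssim\pi(X)$ times. By Cauchy--Schwarz, its endpoints $X_0,X_1$ satisfy
\begin{equation}\label{eq:path}
\E\,(f(X_0)-f(X_1))^2\lesssim\cE(f).
\end{equation}
If $f$ is invariant under relabelling, the same holds for paths of isomorphism classes.

Let $c\ge1$ bound the errors in \eqref{eq:sizes}, for the refined sequences at the end of Section~\ref{sec:handles}. We may assume that $n$ is large. In (a) this follows by increasing $C$, and in (b) bounded $n$ is trivial. In (a) we may also assume $m\ge c$. For otherwise there are $\lesssim1$ states, and any two are joined in $O(1)$ steps, through a matching on vertices isolated in both.

\smallskip
\emph{Making room.} A graph in $\cG_g(n)$ has at least $n/14$ vertices of degree at most $6$. In case (b), isolate $c$ of them by deleting their edges, and let $G^\circ$ be the graph on the other vertices. For a graph $H$ with at most $n$ vertices, let $\hat H$ be $H$ padded with isolated vertices to $n$ vertices.

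In case (a), fix a planar triangulation $P$ with $j=O(1)$ vertices and at least $2c$ edges, and order its edges. If $v(H)\le n-j$ and $m-2c\le e(H)\le m$, let $\hat H$ consist of $H$, padded to $n-j$ vertices, together with a copy of the vertices of $P$ carrying its first $m-e(H)$ edges. Adding or deleting an edge of $H$ is then a single relocation in $\hat H$.

McDiarmid and Wood \cite{MW} show that every edge-maximal graph in $\cG_g(n)$ has at least $3n-O(1)$ edges. So if $C$ is large, any $G\in\cG_g(n,m)$ has a set $F$ of $6(j+c)$ non-edges with $G+F\in\cG_g(n)$. Choose $j+c$ vertices of degree at most $6$, not incident to $F$. Isolate them by relocating their edges into $F$. Then relocate any $c$ edges to the first $c$ edges of a copy of $P$ on $j$ of these vertices. We have reached $\widehat{G^\circ}$, where $G^\circ$ has $n-j-c$ vertices and $m-c$ edges.

In both cases this preparation takes $O(1)$ transitions, and every graph along the way, as well as $G^\circ$, encodes $G$. The isolated vertices can be chosen to avoid any two given vertices.

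\smallskip
\emph{Invariant functions.} An isomorphism class $X$ has mass $\pi(X)=n!\,w(X)\lambda^{e(X)}/Z$. Let $G,G'$ be independent with law $\pi$. Go from $G$ to $\widehat{G^\circ}$. Then follow $\hat H_t$, where $(H_t,H^*_t)$ is the refined sequence for $G^\circ,G'^\circ$. Finally reverse the preparation of $G'$. By \eqref{eq:sizes} and the choice of $c$, all $\hat H_t$ and $\hat H^*_t$ are defined and are states of the chain. They encode $H_t$ and $H^*_t$ respectively.

The first and last stages visit $X$ on average $\lesssim\pi(X)$ times, by \eqref{eq:encode}. In the middle stage $e(H_t)+e(H^*_t)=e(G)+e(G')+O(1)$. By \eqref{eq:encode} and \eqref{eq:exchange}, the expected number of $t$ with $(\hat H_t,\hat H^*_t)=(X,X^*)$ is therefore $\lesssim\pi(X)\pi(X^*)$. Sum over $X^*$ and apply \eqref{eq:path}. This gives $\operatorname{Var}_\pi f\lesssim\cE(f)$ for invariant $f$.

\smallskip
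\emph{Labels.} Let $\tau$ transpose the labels $u$ and $u'$. Make room in $G$ while avoiding these vertices, and let $u''$ be a spare isolated vertex. Move all edges of $u$ to $u''$, then those of $u'$ to $u$, then those of $u''$ to $u'$. Each of these is a splitting with one side empty, and is performed as in Lemma~\ref{lem:simulate}. Then reverse the image of the preparation under $\tau$. This path leads from $G$ to $\tau G$. Each labelled graph on it determines $G$ up to $\lesssim1$ choices, and has $e(G)+O(1)$ edges. So \eqref{eq:path} gives $\E(f(G)-f(\tau G))^2\lesssim\cE(f)$.

Every permutation is a product of fewer than $n$ transpositions, and $\pi$ is invariant under relabelling. Hence the average $\bar f$ of $f$ over all relabellings satisfies $\E(f-\bar f)^2\lesssim\cE(f)$. Also $\cE(\bar f)\le\cE(f)$, by convexity. We conclude that
\[
\operatorname{Var}_\pi f=\operatorname{Var}_\pi\bar f+\E(f-\bar f)^2\lesssim\cE(f).\qedhere
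\]
\end{proof}

\section{Questions and remarks}\label{sec:conc}

\begin{enumerate}
\setcounter{enumi}{-1}
\item Embeddability in a fixed surface can be tested in linear time \cite{Mohar}. Theorem~\ref{thm:main} therefore gives samplers for $\cG_g(n)$, and for $\cG_g(n,m)$ with $m\le3n-C$, which have total variation error $\varepsilon$ and run in time polynomial in $n$ and $\log(1/\varepsilon)$.
\item Making room, applying Proposition~\ref{prop:flatten} and padding maps $\cG_g(n,m)$ into $\cG_0(n,m)$ with polynomial loss. Hence $|\cG_g(n,m)|\le n^{O(1)}|\cG_0(n,m)|$, uniformly over $m\le3n-C$.
\item The proof does not cover the last $O(1)$ values of $m$, where there is no room to store edges while a splitting is performed. For $g=0$ and $m=3n-6$, a relocation is an edge flip.
\item Our exponents are very large, and we have not tried to compute them. What are the true ones? It would be particularly interesting to know how the exponent in (a) varies as $m$ passes through $n/2$ and $n$.
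\item We expect Section~\ref{sec:handles} to extend to non-orientable surfaces, but have not checked this. A genus growing with $n$ seems to need a new idea, as each handle costs a polynomial factor.
\item Does the Glauber dynamics mix rapidly on every minor-closed class whose excluded minors are $2$-connected? Section~\ref{sec:divide} suggests that the difficulty lies in dividing the highly connected members of the class.
\end{enumerate}

\end{document}
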